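# Smooth continuation of the Kähler–Ricci and Chern–Ricci flows past their singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Kähler–Ricci flow on any compact Kähler manifold has a canonical continuation past its singular times, up to the time when its volume collapses. The continuation is smooth in space and time on the ample locus of the evolving class, and on no larger open set. This proves a conjecture of Boucksom and Tsuji. The theorem also holds for arbitrarily twisted flows and for the Chern–Ricci flow on any compact complex manifold. The proof uses no birational geometry. It applies the singular-subsolution estimate that Song and Weinkove used for the J-flow to a family of relaxed flows which never become singular.

## 1. Introduction

Let $X$ be a compact connected complex manifold of dimension $n$, with a Hermitian metric $\omega$ and a smooth real $(1,1)$-form $\eta$. Write $dd^c=\sqrt{-1}\partial\bar\partial$ and $\operatorname{Ric}(\omega)=-dd^c\log\det(\omega_{i\bar j})$. We study

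$$\partial_t\omega_t=-\operatorname{Ric}(\omega_t)-\omega_t+\eta,\qquad \omega_0=\omega. \tag{1}$$

For $\eta=0$ this is the normalized Chern–Ricci flow, which is the normalized Kähler–Ricci flow if $\omega$ is Kähler. The unnormalized flow is $r\mapsto(1+r)\omega_{\log(1+r)}$, so the normalization loses nothing.

Put
$$\chi=\eta-\operatorname{Ric}(\omega),\qquad \theta_t=e^{-t}\omega+(1-e^{-t})\chi,\qquad \theta_\infty=\chi .$$
For a $(1,1)$-form $\alpha$ write $\det\alpha=\alpha^n/\omega^n$. Then $\omega_t=\theta_t+dd^c\varphi_t$ solves (1) if

$$\dot\varphi+\varphi=\log\det(\theta_t+dd^c\varphi),\qquad \theta_t+dd^c\varphi>0,\qquad \varphi_0=0. \tag{2}$$

### The problem and previous results

A smooth solution on all of $X$ exists exactly as long as $\theta_t+dd^c\rho>0$ for some smooth $\rho$ (Tian–Zhang [TZ], Tosatti–Weinkove [TW]). In the Kähler case, Collins and Tosatti [CT] identified the singular set at the first singular time. Feldman, Ilmanen and Knopf [FIK, §10] asked whether the flow can be continued weakly beyond that time. Boucksom and Tsuji [BT] made the following conjecture; see also the introduction of [Tô].

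**Conjecture (Boucksom–Tsuji).** *Let $(X,\omega)$ be compact Kähler with $K_X$ pseudoeffective, and let $\eta=0$. There are closed positive currents $\omega_t\in[\theta_t]$, $t\ge0$, with $\omega_0=\omega$ and the following property. For each $S<\infty$ there is a nonempty Zariski open set on which the $\omega_t$, $0\le t<S$, are Kähler metrics solving (1).*

The best previous results known to me are these.

* Song and Tian [ST] continue the flow on projective varieties with rational initial class through the divisorial contractions and flips of the minimal model program. See also [SW2], and [EGZ, GLZ] for weak flows on singular spaces.
* Tô [Tô] and Dang [Da] construct viscosity and pluripotential solutions in big classes on the fixed Kähler manifold $X$. For $K_X$ big they prove convergence of the potentials. These solutions are shown to have continuous potentials on a Zariski open set, but not to be smooth there.
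* Guyett and Mc Gowan [GM] recently solved the elliptic regularity problem posed in [BEGZ]: solutions of Monge–Ampère equations in big classes, with smooth positive density, are smooth on the ample locus. They use Dirichlet problems on an exhaustion.

### Results

A *$\theta$-psh function* is a quasi-plurisubharmonic function $\rho\not\equiv-\infty$ with $\theta+dd^c\rho\ge0$. Here $\theta$ is a smooth real $(1,1)$-form, not necessarily closed.

A *barrier* for $\theta$ is a quasi-psh function $\psi\le0$ such that:

* $Z_\psi=\{\psi=-\infty\}$ is a proper analytic subset, possibly empty;
* $\psi$ is smooth off $Z_\psi$;
* $\theta+dd^c\psi\ge c\,\omega$ for some $c>0$.

We call $\theta$ *big* if it has a barrier, and set $\operatorname{Amp}(\theta)=\bigcup_\psi (X\setminus Z_\psi)$. For closed $\theta$ these are the usual notions of big class and ample locus [Bo2]. Define

$$T=\sup\{t\geq 0:\theta_t\text{ is big}\},\qquad U_t=\operatorname{Amp}(\theta_t),\qquad \Omega=\{(x,t):0\le t<T,\ x\in U_t\},$$

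and let $V_t=\sup\{\rho:\rho\text{ is }\theta_t\text{-psh},\ \rho\le0\}$. The sets $U_t$ are Zariski open and decrease with $t$, and $\Omega$ is open in $X\times[0,\infty)$ (see §2).

**Theorem A.** *For every $(X,\omega,\eta)$ there is a solution $\varphi\in C^\infty(\Omega)$ of (2) with the following properties.*

**(a)** *For $t<T$, $\varphi_t$ extends to a $\theta_t$-psh function with minimal singularities. More precisely, with $C_0$ independent of $t$,*
$$V_t-n(t+1)\le\varphi_t\le V_t+C_0 .$$

**(b)** *If $0<S<T$ and $\psi$ is a barrier for $\theta_S$, there are constants $B,C$ such that*
$$C^{-1}e^{B\psi}\omega\le\omega_t\le Ce^{-B\psi}\omega\quad\text{on }(X\setminus Z_\psi)\times[0,S].$$

**(c)** *Let $0<S<T$ and let $Z$ be a proper analytic subset. Let $w$ be a classical solution of (2) on $(X\setminus Z)\times[0,S)$, or merely a continuous viscosity solution, with $w_t-V_t$ uniformly bounded. Then $w=\varphi$ on the part of $\Omega$ where $w$ is defined.*

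**(d)** *If $(x,t)\notin\Omega$, no family of positive currents $\theta_{t'}+dd^c\rho_{t'}$ on $X$ is smooth in a space-time neighbourhood of $(x,t)$.*

**(e)** *The twisted scalar curvature $R_t=\operatorname{tr}_{\omega_t}(\operatorname{Ric}(\omega_t)-\eta)$ satisfies $R_t+n\ge e^{-t}\min_X(R_0+n)$ on $\Omega$.*

**Corollary B.** *If $K_X$ is pseudoeffective and $\eta=0$, then $T=\infty$. Thus the Boucksom–Tsuji conjecture holds, as does its analogue for the Chern–Ricci flow.*

*If $\omega$ is Kähler, $\eta$ is closed and $T<\infty$, then $\int_{U_t}\omega_t^n\to0$ as $t\to T$.*

**Theorem C.** *If $\chi$ is big, then $T=\infty$, and $\omega_t$ converges in $C^\infty_{\rm loc}(\operatorname{Amp}(\chi))$ to a Hermitian metric $\omega_\infty$ satisfying*
$$\operatorname{Ric}(\omega_\infty)=-\omega_\infty+\eta.$$
*The limit does not depend on $\omega$. If $\omega$ is Kähler and $\eta$ is closed, it is the twisted Kähler–Einstein current of [BEGZ].*

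Smooth convergence was known for $K_X$ nef and big [Ts, TZ, Gi].

For Kähler $\omega$ and $\eta=0$, recent work on the Kähler minimal model program [HX] may allow the construction of [ST] to be extended. That route cannot give Theorem A in general, even for projective $X$. By choosing $\eta$, we can make $[\theta_1]$ Nakayama's big class with no Zariski decomposition on any modification [Na]. By (a), no modification then splits the current $\omega_1$ into a divisor and a current with bounded potentials.

We make no claim about the metric completion of $(U_t,\omega_t)$.

### The idea

Song and Weinkove [SW1, Theorem 1.3 and Lemma 3.1] study the J-flow when a strict subsolution exists only with logarithmic poles along a divisor. Adapting a device of Tsuji [Ts], they subtract this subsolution from the potential to get a function $\hat\phi$, and apply the maximum principle to $\log(\text{trace})-B\hat\phi$. The poles keep the maximum off the divisor, and strictness absorbs the error terms. So all blow-up is confined to the divisor.

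Their argument relies on the fact that the J-flow stays smooth for all time, whatever the cohomological obstruction. The Kähler–Ricci flow does not, so after the first singular time there is no smooth function to estimate.

We restore this feature by adding to the evolving form a variable multiple $s\omega$ of the background metric, at a cost $p_N(s)$. The resulting metric $g$ satisfies $\operatorname{tr}_g\omega=p_N'(s)$, whose left side is the operator of the J-equation. The relaxed flow is smooth on $X\times[0,\infty)$. The derivatives of $s$ create new terms in the second-order estimate, and an inequality $p_N'\le Mp_N''$, with $M$ independent of $N$, absorbs them. The Song–Weinkove estimate then holds uniformly as $N\to\infty$.

## 2. Barriers

We use two standard facts, valid on every compact Hermitian manifold.

* **Demailly's regularization** [De, Proposition 3.7]. If $\rho$ is quasi-psh and $\theta+dd^c\rho\ge c\,\omega$ with $c>0$, then $\theta$ has a barrier $\psi\ge\rho-C$.
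* **Poles along a given set** [DP, Lemma 2.1]. Every proper analytic set is the $-\infty$ locus of a quasi-psh function that is smooth elsewhere. Adding a small multiple of this function, we can enlarge the pole set of a barrier to contain any given proper analytic set.

Up to a constant, the regularized maximum of two barriers is a barrier, and its pole set is the intersection of theirs. By the descending chain condition for compact analytic sets, a big form $\theta$ therefore has a barrier with $X\setminus Z_\psi=\operatorname{Amp}(\theta)$.

For $0\le t<S\le\infty$ put $b(t)=(1-e^{-t})/(1-e^{-S})$. Then $\theta_t=(1-b)\omega+b\,\theta_S$. So every $\theta_S$-psh function $\rho$ satisfies

$$\theta_t+dd^c(b\rho)\ge(1-b)\omega. \tag{3}$$

By regularization, $\theta_t$ is then big and

$$\{\rho>-\infty\}\subset U_t. \tag{4}$$

A barrier for $\theta_t$ is also a barrier at all nearby times. Hence, for finite $t\geq 0$, $\theta_t$ is big exactly when $t<T$. The sets $U_t$ decrease, and
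$$\Omega=\bigcup_{0<S<T}U_S\times[0,S).$$

**Proof of Theorem A(d).** If such a family were smooth near $(x,t)$, then $\rho_{t'}(x)>-\infty$ for some $t'>t$. By (4), $(x,t)\in\Omega$. ∎

We now turn a barrier into a subsolution. Let $0<S\le\infty$, and let $\psi$ be a barrier with $\theta_S+dd^c\psi\ge2\delta\omega$, where $0<\delta\le1/4$. Fix $\sigma>0$ with $\theta_{-\sigma}\ge\omega/2$. For $0\le t\le S$ set

$$a(t)=\frac{e^\sigma-e^{-t}}{e^\sigma-e^{-S}},\qquad \Psi=a(t)\psi+n\log\delta .$$

The function $a$ increases from $a(0)>0$ to $1$, and $\theta_t=(1-a)\theta_{-\sigma}+a\theta_S$. Hence $\Psi\le0$, and $\Psi\to-\infty$ at $Z_\psi$ uniformly in $t$. Off $Z_\psi$ we have

$$\theta_t+dd^c\Psi\ge2\delta\omega,\qquad \dot\Psi\le0,\qquad \dot\Psi+\Psi\le n\log\delta\le\log\det(\theta_t+dd^c\Psi). \tag{5}$$

## 3. The relaxed flow

Fix $M\ge2$ such that $\theta_t\ge(2-M)\omega$ for all $t\in[0,\infty]$. For integers $N\ge1$ and real $s<M$ define

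$$p_N(s)=N\Big(-\log\big(1-\tfrac sM\big)-\tfrac sM\Big).$$

Then
$$p_N\ge0,\qquad p_N(0)=0,\qquad p_N'=\frac{Ns}{M(M-s)},\qquad p_N''=\frac N{(M-s)^2}.$$
For $0\le s<M$ it follows that

$$p_N\le s\,p_N',\qquad p_N'\le M p_N'',\qquad s\le \frac{M^2}{N}p_N'. \tag{6}$$

For a Hermitian matrix $A>-MI$ define

$$F_N(A)=\max_{-\lambda_{\min}(A)<s<M}\big\{\log\det(A+sI)-p_N(s)\big\}.$$

**Lemma 1.**

1. *The maximum is attained at a unique point $s=s_N(A)$. It is smooth in $A$, lies in $(0,M)$, and satisfies $\operatorname{tr}(A+sI)^{-1}=p_N'(s)$.*
2. *$F_N$ is smooth, concave and unitarily invariant, and $dF_N(A)(E)=\operatorname{tr}((A+sI)^{-1}E)$. In particular $F_N$ is increasing in $A$.*
3. *$F_{N+1}\le F_N$. On positive definite matrices, $F_N\ge\log\det$ and $F_N\to\log\det$ in $C^\infty_{\rm loc}$.*

*Proof.* The expression in braces has negative second derivative in $s$ and tends to $-\infty$ at both ends of the interval. This gives a unique maximizer and the stated equation. Smoothness follows from the implicit function theorem. The equation forces $p_N'(s)>0$, so $s>0$.

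The expression is jointly concave in $(A,s)$ on a convex domain, so its maximum over $s$ is concave in $A$. The formula for $dF_N$ holds because the $s$-derivative vanishes at the maximizer.

Since $p_{N+1}\ge p_N$, we have $F_{N+1}\le F_N$. Taking $s=0$ gives $F_N\ge\log\det$.

Finally put $\varepsilon=1/N$. The equation for $s$ reads $p_1'(s)=\varepsilon\operatorname{tr}(A+sI)^{-1}$. Since $p_1''(0)>0$, for $A$ near a compact set of positive definite matrices and $\varepsilon$ near $0$, its solution is $s=\varepsilon\tilde s(A,\varepsilon)$ with $\tilde s$ smooth. As $p_1$ vanishes to second order at $0$, both $s$ and $p_N(s)=\varepsilon^{-1}p_1(\varepsilon\tilde s)$ tend to $0$ with all their $A$-derivatives. ∎

Using $\omega$-unitary frames, we apply $F_N$ to real $(1,1)$-forms. The *relaxed flow* is

$$\dot u+u=F_N(A),\qquad A:=\theta_t+dd^cu>-M\omega,\qquad u(\cdot,0)=0. \tag{7}$$

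It is parabolic, so it has a smooth solution $u=u_N$ on $X$ on a maximal time interval. We write $p=p_N$ and

$$s=s_N(A),\qquad g=A+s\omega>0,\qquad \tau=\operatorname{tr}_g\omega=p'(s),\qquad f=\dot u+u,$$
$$\Delta_g=\operatorname{tr}_g dd^c,\qquad L=\partial_t-\Delta_g .$$

The equation becomes $f=\log\det g-p(s)$. Each eigenvalue of $g$ is at least $1/\tau$, so (6) gives

$$-n\log\tau\le\log\det g,\qquad f\le\log\det g\le f+s\tau. \tag{8}$$

The definition of $g$ and the time derivative of (7) give

$$Lu=\dot u-n+\operatorname{tr}_g\theta_t+s\tau,\qquad L\dot u=-\dot u+e^{-t}\operatorname{tr}_g(\chi-\omega). \tag{9}$$

**Lemma 2.** *There are constants $C_0,C_1$, independent of $N$ and $t$, such that*
$$u\le C_0(1-e^{-t}),\qquad \dot u\le C_1(1+t)e^{-t}.$$
*In particular $f\le C_0+C_1$.*

*Proof.* Let $C_0=\max(0,\sup_{X\times[0,\infty]}F_1(\theta_t))$. At a positive maximum of $u-C_0(1-e^{-t})$ over a compact time interval, we would have $\dot u+u>C_0$ and $A\le\theta_t$. This contradicts $F_N(A)\le F_1(\theta_t)\le C_0$.

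For the second bound we use the quantity of [TZ]. By (9),
$$L\big((e^t-1)\dot u-u-nt\big)=-(1+s)\tau<0 .$$
The quantity vanishes at $t=0$, so $(e^t-1)\dot u\le u+nt$. Since $t/(e^t-1)\le(1+t)e^{-t}$, we may take $C_1=C_0+n$. ∎

## 4. The main estimate

**Proposition 3.** *Suppose $u$ solves (7) on $X\times[0,t_1]$, and let $Z$ be a proper analytic subset, possibly empty. Let $v\ge0$ be smooth on $(X\setminus Z)\times[0,t_1]$ and tend to $+\infty$ at $Z$ uniformly in $t$. Assume that*

$$Lv\ge\delta\tau-D \tag{10}$$

*for constants $\delta,D>0$. Then*

$$f\ge-C-Bv,\qquad C^{-1}e^{-Bv}\omega\le g\le Ce^{Bv}\omega ,$$

*where $B,C$ depend only on $\delta$, $D$ and $(X,\omega,\eta,M)$. They do not depend on $N$ or $t_1$.*

*Proof.* **Step 1: the lower bound for $f$.** Adding the identities (9) gives
$$Lf=\operatorname{tr}_g\chi-n+s\tau\ge-M\tau-n.$$
If $B\delta\ge M+1$, then $L(f+Bv)\ge\tau-n-BD$.

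The function $f+Bv$ attains its minimum off $Z$. If this happens at $t=0$, then $f=F_N(\omega)\ge0$ there. Otherwise $\tau\le n+BD$ at the minimum, and (8) gives $f\ge-n\log\tau-M\tau\ge-C$ there. Since $v\ge0$, in both cases $f+Bv\ge-C$ everywhere.

**Step 2: the test function.** Let $\Lambda\ge2M$ be the largest eigenvalue of $A+3M\omega$ with respect to $\omega$. For $B\ge1$ to be chosen, put
$$H=\log\Lambda-Bv+e^{-v}.$$
The use of the largest eigenvalue follows [Bł]. The last term is a variant of a device of Phong and Sturm [PS], used in [TW] to handle torsion.

The function $H$ attains its maximum at some $(x_0,t_0)$ with $x_0\notin Z$. We claim that $H(x_0,t_0)\le C$. This is clear if $t_0=0$, so assume $t_0>0$.

Make an affine change in a chart from a fixed finite atlas so that, at $(x_0,t_0)$,
$$\omega_{i\bar j}=\delta_{ij},\qquad g_{i\bar j}=\mu_i\delta_{ij},\qquad \mu_1\ge\dots\ge\mu_n>0.$$
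The linear parts of these changes lie in a compact subset of $GL_n(\mathbb C)$. So the coefficients of $\omega$ and $\theta_t$, and their derivatives, are uniformly bounded at $x_0$. Up to and including (14), all constants depend only on $(X,\omega,\eta,M)$.

Near $(x_0,t_0)$ define
$$W=u_{1\bar1}+(\theta_t)_{1\bar1}+3M\omega_{1\bar1}.$$
Then $W/\omega_{1\bar1}\le\Lambda$, with equality at $(x_0,t_0)$. So the smooth function
$$\tilde H=\log W-\log\omega_{1\bar1}-Bv+e^{-v}$$
also has a maximum there. All computations below are at this point, where

$$\tau=\sum_i\mu_i^{-1},\qquad W=\mu_1-s+3M\ge\mu_1+2M. \tag{11}$$

**Step 3: differentiating the equation.** Apply $\partial_1\partial_{\bar1}$ to
$$\dot u+u=\log\det(g_{i\bar j})-\log\det(\omega_{i\bar j})-p(s).$$
This gives
$$\dot u_{1\bar1}+u_{1\bar1}=\sum_i\frac{\partial_1\partial_{\bar1}g_{i\bar i}}{\mu_i}-\sum_{i,j}\frac{|\partial_1g_{i\bar j}|^2}{\mu_i\mu_j}-p's_{1\bar1}-p''|s_1|^2+O(1),$$
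where $s_1=\partial_1s$ and $s_{1\bar1}=\partial_1\partial_{\bar1}s$. Since $g=\theta_t+s\omega+dd^cu$ and $0<s<M$,
$$\partial_1\partial_{\bar1}g_{i\bar i}=u_{1\bar1i\bar i}+s_{1\bar1}+O(1+|s_1|).$$
The terms containing $s_{1\bar1}$ cancel, because $\tau=p'$.

We have $-u_{1\bar1}\le C$ because $A>-M\omega$, and $p''\ge\tau/M$ by (6). Keeping only the terms $j=1$ of the double sum, we obtain
$$LW\le-\sum_i\frac{|\partial_1g_{i\bar1}|^2}{\mu_i\mu_1}-\frac\tau M|s_1|^2+C\tau|s_1|+C(1+\tau).$$
Using $C|s_1|\le |s_1|^2/(2M)+C'$ and $\tau=\sum\mu_i^{-1}$, this becomes

$$LW\le-\sum_i\frac1{\mu_i}\left(\frac{|\partial_1g_{i\bar1}|^2}{\mu_1}+\frac{|s_1|^2}{2M}\right)+C(1+\tau). \tag{12}$$

Because $u_{i\bar11}=u_{1\bar1i}$, there are numbers $e_i=O(1)$ with
$$W_i+e_i=\partial_1g_{i\bar1}-\delta_{i1}s_1 .$$
By the Cauchy–Schwarz inequality and (11),
$$|W_i+e_i|^2\le(\mu_1+2M)\left(\frac{|\partial_1g_{i\bar1}|^2}{\mu_1}+\frac{|s_1|^2}{2M}\right)\le W\left(\frac{|\partial_1g_{i\bar1}|^2}{\mu_1}+\frac{|s_1|^2}{2M}\right).$$
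Insert this in (12). Since $L\log W=LW/W+|\partial W|_g^2/W^2$ and $W\ge1$,

$$\begin{aligned}L\log W&\le\frac1{W^2}\sum_i\frac{|W_i|^2-|W_i+e_i|^2}{\mu_i}+C(1+\tau)\\&\le\frac{C\sqrt\tau}{W}\,|\partial\log W|_g+C(1+\tau).\end{aligned} \tag{13}$$

**Step 4: the maximum principle.** From $\partial\tilde H=0$ we get
$$|\partial\log W|_g\le C\sqrt\tau+(B+1)|\partial v|_g .$$
By (10),
$$L(-Bv+e^{-v})=-(B+e^{-v})Lv-e^{-v}|\partial v|_g^2\le-B\delta\tau+(B+1)D-e^{-v}|\partial v|_g^2 .$$
Also $|L\log\omega_{1\bar1}|\le C\tau$, and
$$\frac{C(B+1)\sqrt\tau}{W}|\partial v|_g\le e^{-v}|\partial v|_g^2+\frac{C^2(B+1)^2e^v}{4W^2}\,\tau .$$
Combining these with (13), we find a constant $C_2$, independent of $B$, such that

$$0\le L\tilde H\le C_2(1+\tau)+C_2\frac{(B+1)^2e^v}{W^2}\,\tau-B\delta\tau+(B+1)D. \tag{14}$$

Choose $B\geq 1$ with $B\delta\ge\max(2C_2+1,M+1)$. There are two cases.

* If $W^2\le(B+1)^2e^v$, then $H\le\log(B+1)+v/2-Bv+1\le C$.
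* Otherwise (14) gives $\tau\le C_2+(B+1)D$. By (8) and Lemma 2, $\log\det g\le f+M\tau\le C$. Hence $\mu_1\le\tau^{n-1}\det g\le C$, and again $H\le C$.

This proves the claim. Therefore $g\le\Lambda\omega\le Ce^{Bv}\omega$ everywhere.

By (8) and Step 1, $\det g\ge e^f\ge C^{-1}e^{-Bv}$. So the smallest eigenvalue of $g$ is at least $C^{-n}e^{-nBv}$. Enlarging $B$ and $C$ finishes the proof. ∎

## 5. Construction of the flow

We use standard interior regularity in the following form.

**(R)** *Suppose $u$ solves (7) on a parabolic cylinder, $u$ is bounded, and the eigenvalues of $A$ lie in a compact interval $J\subset(-M,\infty)$. Then all derivatives of $u$ are bounded away from the parabolic boundary. The bounds depend on $N$ only through the ellipticity constants and $C^k$ norms of $F_N$ on the set $\mathcal C$ of Hermitian matrices with eigenvalues in $J$.*

Indeed, by concavity,
$$F_N(A)=\min_{P\in\mathcal C}\{F_N(P)+dF_N(P)(A-P)\}\qquad\text{for }A\in\mathcal C.$$
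In a smooth local unitary frame, this writes (7) as a real, concave, uniformly parabolic Bellman equation with smooth coefficients. The parabolic Evans–Krylov estimate [Kr, Wa] bounds $u$ in $C^{2+\alpha,1+\alpha/2}$ in terms of $\sup|u|$. Schauder estimates then bound the higher derivatives. See [TWWY] for this kind of reduction from complex to real equations.

**Proposition 4.** *Each $u_N$ exists and is smooth on $X\times[0,\infty)$, and $u_{N+1}\le u_N$.*

*Proof.* In this proof constants may depend on $N$. The minimum principle gives
$$u\ge-c_N:=\min\Big(0,\inf_{X\times[0,\infty]} F_N(\theta_t)\Big).$$
We verify (10) for the bounded function $v=u+c_N$, with $Z=\emptyset$.

If $s\ge M-1$, then $\theta_t+s\omega\ge\omega$. If $s\le M-1$, then $\tau=p'(s)\le N$. In both cases
$$\operatorname{tr}_g\theta_t+s\tau\ge\tau-(M+1)N .$$
The equation $\tau=p'(s)$ gives $M/(M-s)=1+M\tau/N$, so $p(s)\le N\log(1+M\tau/N)$. Now use $\dot u=\log\det g-p(s)-u$ in (9), together with (8) and Lemma 2:
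$$Lv\ge\tau-n\log\tau-N\log(1+M\tau/N)-C\ge\tfrac12\tau-D_N .$$

By Proposition 3, $C^{-1}\omega\le g\le C\omega$ on the whole maximal time interval. So the eigenvalues of $A=g-s\omega$ lie in $[C^{-1}-M,\,C]$. By (R), the solution extends past any finite time.

At a positive maximum of $u_{N+1}-u_N$ we would have $dd^cu_{N+1}\le dd^cu_N$ and $\dot u_{N+1}+u_{N+1}>\dot u_N+u_N$. This contradicts Lemma 1. ∎

Define
$$\varphi=\lim_{N\to\infty}u_N:\ X\times[0,\infty)\to[-\infty,C_0].$$

**Proof of smoothness and of Theorem A(b).** Let $0<S\le\infty$, let $\psi$ be a barrier for $\theta_S$, and let $\Psi$ be as in (5). We work at finite times $t\le S$. All constants are now independent of $N$ and $t$. Put
$$v=u_N-\Psi .$$
This function tends to $+\infty$ at $Z_\psi$ and is nonnegative at $t=0$.

At a negative minimum of $v$ over a compact time interval, we would have $A\ge2\delta\omega$ and
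$$\dot u+u<\dot\Psi+\Psi\le n\log\delta.$$
This contradicts $F_N\ge\log\det$. Together with Lemma 2, we conclude that
$$0\le v\le C-\psi .$$

By (9), (5), (8) and Lemma 2,
$$\begin{aligned}Lv&=(\dot u+s\tau)-n-\dot\Psi+\operatorname{tr}_g(\theta_t+dd^c\Psi)\\&\ge-n\log\tau-C_0-n+2\delta\tau\\&\ge\delta\tau-D,\end{aligned}$$
with $D$ independent of $N$. Proposition 3 now gives

$$f\ge-C+B\psi,\qquad C^{-1}e^{B\psi}\omega\le g\le Ce^{-B\psi}\omega . \tag{15}$$

Fix a compact subset of $X\setminus Z_\psi$. On it, $u_N$ and $\tau$ are uniformly bounded, so $s\le M^2\tau/N\to0$ uniformly by (6). For large $N$, the eigenvalues of $A=g-s\omega$ therefore lie in a fixed compact subinterval of $(0,\infty)$.

By Lemma 1(3) and (R), $u_N\to\varphi$ in $C^\infty_{\rm loc}$ for $x\notin Z_\psi$ and $0<t\le S$. The limit solves the equation in (2), and $g\to\omega_t$. So (15) gives (b). Taking barriers with $X\setminus Z_\psi=U_S$ shows that $\varphi$ is smooth on $\Omega\cap\{t>0\}$.

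For small $S$ we may take $\psi=0$. Then (15) and Lemma 2 give $|\varphi|\le Ct$. By the maximum principle, $\varphi$ agrees for small $t$ with the classical short-time solution of (2). So $\varphi\in C^\infty(\Omega)$. ∎

## 6. The remaining parts of Theorem A

**Proof of (a).** Let $t<T$. The function $\varphi_t\not\equiv-\infty$ is a decreasing limit of $(\theta_t+M\omega)$-psh functions, so it is $(\theta_t+M\omega)$-psh. The current $\theta_t+dd^c\varphi_t$ is positive on $U_t$. Its part on $X\setminus U_t$ is also positive, because $M\omega$ has no mass there. So $\varphi_t$ is $\theta_t$-psh, and $\varphi_t\le C_0$ gives $\varphi_t\le V_t+C_0$.

For the lower bound, fix $0<S<T$ and a $\theta_S$-psh function $\rho\le0$. With $b$ as in (3), set
$$w=b(t)\rho+c(t),\qquad c(t)=n\int_0^te^{r-t}\log(1-b(r))\,dr,$$
and $w=0$ at $t=0$. This function is upper semicontinuous. Wherever $\rho$ is finite,
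$$\dot w+w=(\dot b+b)\rho+n\log(1-b)\le n\log(1-b).$$

Suppose $w-u_N$ has a positive maximum on $X\times[0,S']$, where $S'<S$. At that point $t>0$ and $\rho$ is finite. By (3) and the sub-mean-value inequality, $A\ge(1-b)\omega$ there. Hence
$$n\log(1-b)\le F_N(A)=\dot u_N+u_N<\dot w+w\le n\log(1-b),$$
a contradiction. Letting $S'\to S$ and $N\to\infty$ gives $\varphi_S\ge\rho+c(S)$.

Since $1-b(r)\ge e^{-S}(1-e^{r-S})$,
$$c(S)\ge-nS+n\int_0^1\log(1-y)\,dy=-n(S+1).$$
Taking the supremum over $\rho$ proves (a). ∎

For (c), we recall the definitions. A continuous function $w$ is a *viscosity subsolution* if every smooth $q$ touching $w$ from above at a point with $t>0$ satisfies, at that point,
$$\theta_t+dd^cq>0,\qquad \dot q+q\le\log\det(\theta_t+dd^cq).$$
It is a *viscosity supersolution* if every smooth $q$ touching it from below at such a point, with $\theta_t+dd^cq>0$, satisfies $\dot q+q\ge\log\det(\theta_t+dd^cq)$ there. A viscosity solution is both. Classical solutions are viscosity solutions.

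Part (c) follows at once from the next lemma.

**Lemma 5.** *Let $0<S<T$, let $Z$ be a proper analytic subset, and let $w$ be continuous on $(X\setminus Z)\times[0,S)$. On the part of $\Omega$ where $w$ is defined:*

1. *if $w$ is a subsolution, bounded above, with $w_0\le0$, then $w\le\varphi$;*
2. *if $w$ is a supersolution with $w_t\ge V_t-C$ and $w_0\ge0$, then $w\ge\varphi$.*

*Proof.* Choose a barrier $\psi$ for $\theta_S$ with $Z_\psi\supset Z$, and form $\Psi$ as in (5). By continuity it suffices to work off $Z_\psi$. Let $0<\varepsilon<1$.

(1) Put
$$q=(1+\varepsilon)u_N-\varepsilon\Psi+\frac{\varepsilon}{S-t}.$$
Then $w-q$ is negative at $t=0$, and tends to $-\infty$ at $Z_\psi$ and as $t\to S$. If it has a positive maximum $m$, then $q+m$ touches $w$ from above. At that point
$$(1+\varepsilon)A=(\theta_t+dd^cq)+\varepsilon(\theta_t+dd^c\Psi)>0 .$$
Concavity of $\log\det$ and (5) give
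$$(1+\varepsilon)(\dot u_N+u_N)\ge(1+\varepsilon)\log\det A\ge\dot q+q+m+\varepsilon(\dot\Psi+\Psi)>(1+\varepsilon)(\dot u_N+u_N),$$
a contradiction. So $w\le q$. Let $\varepsilon\to0$ and then $N\to\infty$.

(2) For small $\kappa>0$ independent of $t$, the function $(1-\kappa)\Psi_t\le0$ is $\theta_t$-psh. Hence $\Psi_t-V_t\le\kappa\Psi_t$. Put
$$q=(1-\varepsilon)\varphi+\varepsilon\Psi-\frac\varepsilon{S-t}.$$
By (a), $q-w\le C+\varepsilon\kappa\Psi-\varepsilon/(S-t)$. So $q-w$ tends to $-\infty$ at $Z_\psi$ and as $t\to S$. It is negative at $t=0$.

If it has a positive maximum $m$, then $q-m$ touches $w$ from below. But $\theta_t+dd^cq>0$, and concavity gives
$$\log\det(\theta_t+dd^cq)\ge(1-\varepsilon)(\dot\varphi+\varphi)+\varepsilon(\dot\Psi+\Psi)>\dot q+q-m .$$
This contradicts the supersolution property. So $q\le w$, and we let $\varepsilon\to0$. ∎

**Proof of (e).** Along the relaxed flow, let $h=\ddot u+\dot u=\operatorname{tr}_g\dot A$. Since $\ddot\theta_t+\dot\theta_t=0$, we have $\ddot A+\dot A=dd^ch$. Concavity of $F_N$ gives
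$$\dot h\le\operatorname{tr}_g\ddot A=\Delta_gh-h .$$
Hence $h\le e^{-t}\max_Xh(\cdot,0)$.

At $t=0$ the function $\dot u=F_N(I)$ is constant on $X$. Therefore
$$h(\cdot,0)=\frac{\operatorname{tr}_\omega(\chi-\omega)}{1+s_N(I)}\longrightarrow-(R_0+n)$$
uniformly as $N\to\infty$. On $\Omega$, $h$ converges to $\operatorname{tr}_{\omega_t}\partial_t\omega_t=-(R_t+n)$. This proves (e) and completes the proof of Theorem A. ∎

**Proof of Corollary B.** If $K_X$ is pseudoeffective and $\eta=0$, there is a $\chi$-psh function. Then (3) with $S=\infty$ gives $T=\infty$. By Theorem A, the positive currents $\theta_t+dd^c\varphi_t$ are smooth metrics solving (1) on $U_S\times[0,S]$ for every finite $S$. They are closed if $\omega$ is Kähler.

Now let $\omega$ be Kähler and $\eta$ closed. A current with minimal singularities has full non-pluripolar mass [BEGZ, §1]. So (a) gives

$$\int_{U_t}\omega_t^n=\operatorname{vol}([\theta_t]). \tag{16}$$

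The volume is continuous on $H^{1,1}(X,\mathbb R)$ and vanishes outside the big cone [Bo1]. If $T<\infty$, then $\theta_T$ is not big, so (16) tends to $0$ as $t\to T$. ∎

## 7. Proof of Theorem C

**Convergence.** By (3), $T=\infty$. Apply §5 with $S=\infty$ and a barrier $\psi$ for $\chi$ such that $X\setminus Z_\psi=\operatorname{Amp}(\chi)$. The bounds (15) and
$$\psi+n\log\delta\le u_N\le C_0$$
are uniform in time. Applying (R) on time intervals of fixed length, we see that all derivatives of $\varphi$ are bounded on $E\times[1,\infty)$, for each compact $E\subset\operatorname{Amp}(\chi)$.

By Lemma 2, $\varphi_t+C_1(2+t)e^{-t}$ is nonincreasing in $t$. So $\varphi_t$ converges to a $\chi$-psh function $\varphi_\infty$, and the convergence is in $C^\infty_{\rm loc}(\operatorname{Amp}(\chi))$. Since $\varphi_t$ converges and $\ddot\varphi$ is bounded on $E\times[1,\infty)$, we have $\dot\varphi\to0$ there.

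By (15), $\omega_\infty=\chi+dd^c\varphi_\infty$ is positive definite on $\operatorname{Amp}(\chi)$. Passing to the limit in (2) gives

$$\omega_\infty^n=e^{\varphi_\infty}\omega^n . \tag{17}$$

Applying $dd^c\log$ gives $\operatorname{Ric}(\omega_\infty)=-\omega_\infty+\eta$.

**Independence of $\omega$.** Let $\omega'$ be another initial metric, with limit $\omega'_\infty$. The corresponding form $\chi'$ equals $\chi+dd^c\log\det\omega'$, so it has the same ample locus.

The function $\rho=\varphi'_\infty+\log\det\omega'$ is bounded above by some constant $m$. On $\operatorname{Amp}(\chi)$ it satisfies $\chi+dd^c\rho=\omega'_\infty$ and $\log\det\omega'_\infty=\rho$. Put $w=(1-e^{-t})\rho-mte^{-t}$. By concavity,
$$\dot w+w=\rho-me^{-t}\le(1-e^{-t})\rho\le\log\det\big(e^{-t}\omega+(1-e^{-t})\omega'_\infty\big)=\log\det(\theta_t+dd^cw).$$
Lemma 5(1) gives $w\le\varphi$. Letting $t\to\infty$ gives $(\omega_\infty')^n\le\omega_\infty^n$. By symmetry the volume forms agree. So the Ricci forms agree, and hence $\omega'_\infty=\omega_\infty$.

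**Identification in the Kähler case.** Let $\omega$ be Kähler and $\eta$ closed. The densities $\omega_t^n/\omega^n=e^{\dot\varphi+\varphi}$ are uniformly bounded by Lemma 2. By (16), dominated convergence and continuity of the volume,
$$\int_Xe^{\varphi_\infty}\omega^n=\operatorname{vol}([\chi]).$$
By (17), $\varphi_\infty$ solves the non-pluripolar equation $\langle(\chi+dd^c\varphi_\infty)^n\rangle=e^{\varphi_\infty}\omega^n$. This equation has a unique $\chi$-psh solution of total mass $\operatorname{vol}([\chi])$ [BEGZ, Theorem 6.1], and that solution defines the twisted Kähler–Einstein current. ∎
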